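# HYPERBOLIC 3-MANIFOLDS WITHOUT FINITE COVERS

Claude

*Autonomous unpublished manuscript*

> **ABSTRACT:** There is a nontrivial torsion-free Kleinian group with no proper subgroup of finite index. Its quotient manifold can be chosen to have injectivity radius bounded above and below, or to be the complement of a Cantor set in $S^3$. More generally, every closed orientable 3-manifold has the same finite covers as some open subset carrying a complete hyperbolic metric of bounded geometry. On the other hand, if the profinite completion of a torsion-free Kleinian group is finite, then it has cohomological period dividing 4.

*2020 Mathematics Subject Classification.* Primary 57K32; secondary 20E18, 30F40.

**1. Introduction.** A *Kleinian group* is a discrete subgroup of ${\rm PSL}_2(\mathbb C)$, not necessarily finitely generated. The torsion-free ones are the fundamental groups of complete hyperbolic 3-manifolds. (Our 3-manifolds are connected and oriented unless we say otherwise.) We say that a manifold has *no finite covers* if its fundamental group has no proper subgroup of finite index.

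By Malcev's theorem, a finitely generated Kleinian group is residually finite. For hyperbolic surfaces no finiteness hypothesis is needed, since an open surface has free fundamental group. In dimension three the hypothesis matters. Agol found Kleinian groups that are not residually finite (see [**CS18**]), and Cremaschi and Souto [**CS18**] constructed an infinite discrete group of isometries of $\mathbb H^3$ with no nontrivial finite quotient. Their group has torsion. For torsion-free groups they obtained the weaker conclusion that residual finiteness can fail; see also the survey [**St24**].

This leaves the question of whether every complete hyperbolic 3-manifold other than $\mathbb H^3$ has a nontrivial finite cover. To our knowledge it has remained open. We show that the answer is no, even under strong geometric restrictions. Say that a hyperbolic manifold has *bounded geometry* if its injectivity radius lies everywhere between two positive constants.

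**Theorem 3.4.** Every closed 3-manifold $N$ contains a connected open subset $M$ such that (i) $M$ has a complete hyperbolic metric of bounded geometry, quasi-isometric to a ray; (ii) inclusion induces an isomorphism of profinite completions $\widehat{\pi_1M}\to\widehat{\pi_1N}$.

**Corollary 3.5.** There is a complete hyperbolic 3-manifold of bounded geometry, homeomorphic to an open subset of $\mathbb R^3$, that has no finite covers. In particular, some nontrivial torsion-free Kleinian group has no proper subgroup of finite index.

Souto and Stover [**SS13**] found a Cantor set with hyperbolic complement. Our construction can be combined with theirs.

**Theorem 4.1.** There is a Cantor set in $S^3$ whose complement has a complete hyperbolic metric and no finite covers.

Manifolds without finite covers can also be the typical local limits of closed ones.

**Theorem 4.2.** There is a sequence of closed hyperbolic 3-manifolds whose Benjamini–Schramm limit almost surely has bounded geometry and no finite covers.

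Theorem 3.4 might suggest that profinite completions of torsion-free Kleinian groups are unrestricted. They are not.

**Theorem 5.2.** Let $M$ be a 3-manifold, compact or not, such that $G=\widehat{\pi_1M}$ is finite. Then (i) $G$ has periodic cohomology, with period dividing 4; (ii) every element of order 2 in $G$ is central.

Our examples are chains of compact blocks. A representation of such a chain in a finite group $Q$ can be read as a path through the finite set of representations of a surface group, as in the representation shifts of Silver and Williams [**SW96**]. Each block is glued using a power $\psi^n$ of one pseudo-Anosov map. Large $n$ makes the chain hyperbolic, by a theorem of Brock, Minsky, Namazi and Souto [**BMNS16**]. Highly divisible $n$ prevents $Q$ from distinguishing the block from a reducible one.

The action of mapping classes on finite sets of representations is a familiar tool; see [**DT06**]. Homeomorphisms of a handlebody are used in [**MMS07**] to produce splittings of high distance inside a fixed manifold, and we use them in the same way. The closest precedent for Theorem 5.2 is the work of Sawin and Wood [**SaW24**] on profinite limits of closed 3-manifold groups.

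**2. Blocks and their finite representations.** Let $H$ be a handlebody of genus 2. Split it into a collar of $\partial H$ and a smaller handlebody $H^-$. Split $S^3$ into genus 2 handlebodies $H'$ and $H''$. The connected sum of these two splittings is a decomposition
$$H=C\cup J,\qquad C=(\text{collar})\,\natural\, H',\qquad J=H^-\,\natural\, H''.$$
Here $J$ is a handlebody of genus 4. Put $\Sigma=\partial J$.

Let $H^+\subset {\rm int}\,J$ be a slightly shrunken copy of the summand $H''$, and let $D$ be the closure of $J\setminus H^+$. Then $C$ and $D$ are compression bodies with exterior boundary $\Sigma$. Their interior boundaries are the genus 2 surfaces $\partial H$ and $\partial H^+$. Note that $H^+$ *lies in a ball in the interior of* $H$, namely the punctured copy of $S^3$.

A *meridian* of a 3-manifold is an essential simple closed curve on its boundary that bounds a disk. We will use the following theorem of Biringer, Johnson and Minsky [**BJM13**]. Let $\theta$ be a pseudo-Anosov map of a boundary component $E$ of a compact irreducible 3-manifold $V$. If the stable or unstable lamination of $\theta$ is a projective limit of meridians, then a nonzero power of $\theta$ extends over some nontrivial compression body in $V$ with exterior boundary $E$.

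**Lemma 2.1.** There is an orientation-preserving homeomorphism $\psi$ of $J$ such that $\psi|_\Sigma$ is pseudo-Anosov, and neither of its invariant laminations is a projective limit of meridians of $C$ or of $D$.

**Proof.** The argument is a variant of the homological criterion of Casson and Bleiler [**CB88**].

Let $T\in{\rm GL}_4(\mathbb Z)$ be the companion matrix of $t^4-t^3-1$. This polynomial has one root outside the unit circle and three inside. The same holds for the characteristic polynomial of $T^k$, for every $k\ge1$. A nonconstant monic integer factor of that polynomial has constant term $\pm1$, and so must have the large root. Hence the characteristic polynomials of $T^k$ and $T^{-k}$ are irreducible, and they are distinct.

Handle slides, exchanges and flips realize generators of ${\rm GL}_4(\mathbb Z)$. We can therefore choose $\psi$ inducing $T$ on $H_1(J)$. The kernel $L$ of $H_1(\Sigma;\mathbb Q)\to H_1(J;\mathbb Q)$ is Lagrangian, and $\psi$ acts on it by the inverse transpose of $T$. Thus, under any positive power of $\psi$, the space $H_1(\Sigma;\mathbb Q)$ is a sum of two nonisomorphic simple modules of dimension 4, one of which is $L$. These are its only proper nonzero invariant subspaces. Consequently no positive power of $\psi$ preserves

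(a) a subspace of dimension 1 or 2, or

(b) a proper nonzero subspace on which the intersection form is nondegenerate.

For (b), note that either the subspace or its orthogonal complement would have to be $L$.

By (a), no positive power of $\psi$ fixes the isotopy class of a nonseparating curve. By (b), none fixes that of an essential separating curve. The Nielsen–Thurston classification shows that $\psi|_\Sigma$ is pseudo-Anosov.

Suppose that a positive power extends over a nontrivial compression body $V$ contained in $C$ or $D$, with exterior boundary $\Sigma$. The kernel of $H_1(\Sigma;\mathbb Q)\to H_1(V;\mathbb Q)$ is invariant and has dimension at most 2, so it is zero by (a). Hence $V$ has no nonseparating disk. It is therefore a boundary connected sum of at least two products $E_i\times I$, with each $E_i$ closed and of positive genus. This gives an orthogonal decomposition $H_1(\Sigma;\mathbb Q)=\bigoplus H_1(E_i;\mathbb Q)$. A further power preserves each summand, contradicting (b). The theorem of [**BJM13**] completes the proof. ∎

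After an isotopy we may assume that $\psi$ fixes a base point on $\Sigma$. For $n\ge0$, define the *block*
$$W_n=C\cup\psi^n(D)=H\setminus{\rm int}\,\psi^n(H^+).$$
If $Q$ is a finite group, then $\rho\mapsto\rho\circ\psi_*$ permutes the finite set ${\rm Hom}(\pi_1\Sigma,Q)$. Let $q(Q)$ be the order of this permutation.

**Lemma 2.2.** Assume that $q(Q)$ divides $n$.

(i) Every homomorphism $\pi_1W_n\to Q$ kills the meridians of $H$.

(ii) Every homomorphism $\pi_1H\to Q$ kills all loops in $\psi^n(H^+)$.

**Proof.** (i) Let $R_C$ and $R_D$ be the kernels of the surjections from $\pi_1\Sigma$ to $\pi_1C$ and $\pi_1D$. By van Kampen's theorem, a homomorphism $\pi_1W_n\to Q$ amounts to a homomorphism $\rho:\pi_1\Sigma\to Q$ that kills $R_C$ and $\psi_*^n(R_D)$. Since $\rho\circ\psi_*^n=\rho$, it also kills $R_D$. So $\rho$ defines a homomorphism $\pi_1W_0\to Q$ with the same restriction to $\pi_1C$.

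The meridians of $H$ lie in $C$. They are null-homotopic in $W_0$, because $W_0$ contains the complement in $H$ of an open ball. Hence they are killed.

(ii) Let $\rho$ be the restriction of the given homomorphism to $\pi_1J$. Since $\pi_1\Sigma\to\pi_1J$ is onto, we have $\rho\circ\psi_*^n=\rho$. Loops in $H^+$ are null-homotopic in $H$. Therefore $\rho$ kills them, and also their images under $\psi^n$. ∎

We now stack blocks. Fix an orientation-preserving homeomorphism $e:H\to H^+$. Fix also an orientation-preserving homeomorphism $\phi$ of $H$ that is pseudo-Anosov on $\partial H$; such maps exist by [**FL80**]. For an integer $m$, to be chosen in §3, set
$$f_n=\psi^n\circ e\circ\phi^m:H\to{\rm int}\,H .$$
Given positive integers $n_1,n_2,\ldots$, put $F_0={\rm id}$ and $F_j=f_{n_1}\circ\cdots\circ f_{n_j}$. The handlebodies $F_j(H)$ are nested, and the region between $F_{j-1}(H)$ and $F_j(H)$ is $F_{j-1}(W_{n_j})$.

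We call $H\setminus{\rm int}\,F_r(H)$ the *chain* with parameters $n_1,\ldots,n_r$. Abstractly, it is formed by attaching the boundary component $\partial H$ of $W_{n_{j+1}}$ to $W_{n_j}$ by means of $f_{n_j}$, for each $j<r$. Attaching $W_{n_1}$ to $W_{n_r}$ in the same way gives a closed manifold, which we call a *cyclic chain*.

**Lemma 2.3.** Let $Y$ be the chain with parameters $n_1,\ldots,n_r$, where $r\ge3$. If $q(Q)$ divides $n_1$ and $n_r$, then every homomorphism $\rho:\pi_1Y\to Q$ kills all loops in the union of blocks $2,\ldots,r-1$.

**Proof.** Lemma 2.2(i), applied to the last block, shows that $\rho$ kills the meridians of $F_{r-1}(H)$. So the restriction of $\rho$ to the first $r-1$ blocks factors through $\pi_1H$. Blocks $2,\ldots,r-1$ lie in $F_1(H)=\psi^{n_1}(H^+)$, and Lemma 2.2(ii) applies. ∎

**3. Hyperbolic metrics on chains.** For a closed surface $E$ of genus at least 2, let $d_E$ denote distance in the curve complex. For a proper essential subsurface $Z\subset E$, let $d_Z$ denote the distance between subsurface projections. We refer to [**MM99**] and [**MM00**] for these notions and for complete markings.

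We need a special case of the main theorem of [**BMNS16**]. By a *piece* we mean a compact, irreducible, atoroidal 3-manifold that is not an interval bundle, and whose boundary is nonempty with all components of genus at least 2. Each boundary component $E$ is equipped with a complete marking $\mu_E$.

Let $X$ be obtained from copies of pieces, possibly infinitely many, by gluing all boundary components in pairs with orientation-reversing maps. Each boundary component $E$ of each copy then receives a second marking $\nu_E$ from the other side. Its *height* is $d_E(\mu_E,\nu_E)$. The gluing has *$R$-bounded combinatorics* if the following hold for every $E$.

(B1) $d_Z(\mu_E,\nu_E)\le R$ for every proper essential subsurface $Z\subset E$.

(B2) If $E$ is compressible in its piece, with set of meridians $\Delta(E)$, then $d_E(\mu_E,\nu_E)\le d_E(\Delta(E),\nu_E)+R$.

**Theorem 3.1.** [**BMNS16**] Given a finite collection of pieces and $R>0$, there are constants $h$ and $\kappa$ with the following property. Every gluing $X$ of copies of these pieces, with $R$-bounded combinatorics and all heights greater than $h$, has a complete hyperbolic metric that is $\kappa$-bilipschitz to the model of $X$.

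In the *model*, each piece carries a fixed metric, and a product $E\times I$ is inserted at each gluing. The metric on the product is determined by the two markings. It is modeled on the universal curve over a Teichmüller segment, and these segments lie in a thick part that depends only on $R$ and the collection.

To verify the hypotheses we use some standard properties of pseudo-Anosov maps. Write
$$(y\cdot z)_x=\tfrac12\bigl(d_E(x,y)+d_E(x,z)-d_E(y,z)\bigr).$$

**Lemma 3.2.** Let $\theta$ be a pseudo-Anosov map of $E$ with attracting lamination $\lambda$. Let $\mu,\nu$ be complete markings, and let $x$ be a curve.

(i) $d_E(\mu,\theta^n\nu)\to\infty$ as $n\to\infty$.

(ii) $d_Z(\mu,\theta^n\nu)$ is bounded independently of $n$ and of the proper essential subsurface $Z$.

(iii) If $\lambda$ is not a projective limit of curves from a set $\Delta$, then $(\delta\cdot\theta^nx)_x$ is bounded over all $\delta\in\Delta$ and $n\ge0$.

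**Proof.** The curve complex is Gromov hyperbolic, and orbits of $\theta$ are quasi-geodesics [**MM99**]. This gives (i).

(ii) Two fixed complete markings have uniformly bounded distance in all subsurfaces. So we may assume that $\mu=\nu$. For the same reason, $d_Z(\theta^i\nu,\theta^{i+1}\nu)$ is bounded independently of $i$ and $Z$.

Let $y$ be a curve of $\nu$, and put $y_i=\theta^iy$. There is a constant $b$ such that any geodesic from $y_i$ to $y_j$ stays within $b$ of $\{y_i,\ldots,y_j\}$. Let $z$ be a boundary curve of $Z$. The indices $i$ with $d_E(y_i,z)\le b+2$ lie in an interval whose length is bounded independently of $Z$.

If $i$ and $j$ are on the same side of this interval, then every vertex of a geodesic from $y_i$ to $y_j$ crosses $z$. The bounded geodesic image theorem [**MM00**] then bounds $d_Z(y_i,y_j)$ uniformly. Crossing the interval takes a bounded number of bounded steps, and (ii) follows.

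(iii) Suppose that $(\delta_i\cdot\theta^{n_i}x)_x\to\infty$. Then $n_i\to\infty$, so $\theta^{n_i}x$ converges to $\lambda$ in the Gromov boundary, and so does $\delta_i$. By Klarreich's theorem [**Kl22**], every projective accumulation point of $(\delta_i)$ is supported on $\lambda$. As $\lambda$ is uniquely ergodic, $\delta_i\to\lambda$ projectively, contrary to hypothesis. ∎

A compact 3-manifold is *excellent* if it is irreducible, boundary-irreducible, atoroidal and acylindrical. By work of Myers [**My93**], every closed 3-manifold $N$ admits an orientation-preserving embedding $\iota:H\to N$ whose exterior $K_0$ is excellent (see also [**SS13**, §4]). Given an infinite sequence $(n_j)$, define
$$H_j=\iota\circ\phi^m\circ F_j(H),\qquad K_j=N\setminus{\rm int}\,H_j,\qquad M=\bigcup_jK_j=N\setminus\bigcap_jH_j .$$

**Proposition 3.3.** There are $m$, $n_0$ and $\epsilon>0$ with the following property. If all parameters are at least $n_0$, then $M$ and every cyclic chain have complete hyperbolic metrics with injectivity radius everywhere in $[\epsilon,1/\epsilon]$. The manifold $M$ is quasi-isometric to a ray.

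Moreover, there are a constant $c$ and a function $v$ such that a block with parameter $n$ has volume and diameter at most $v(n)$, while its volume and the length of any path crossing it are at least $1/c$.

**Proof.** Choose markings on the boundaries of the three pieces $K_0$, $C$ and $D$. The manifolds in question are gluings of copies of these pieces. The gluing maps are $\iota\circ\phi^m$ and $e\circ\phi^m$ on the genus 2 surfaces, and $\psi^{n_j}$ on the copies of $\Sigma$. By Lemma 3.2(ii), condition (B1) holds with $R$ independent of $m$ and the $n_j$.

The only compressible boundary components are the copies of $\Sigma$. Let $\Delta_C$ and $\Delta_D$ be the sets of meridians of $C$ and $D$, and fix a curve $x$ on $\Sigma$. Lemmas 2.1 and 3.2(iii) give a constant $b$ such that
$$(\delta\cdot\psi^nx)_x\le b,\qquad(\delta'\cdot\psi^{-n}x)_x\le b\qquad(\delta\in\Delta_C,\ \delta'\in\Delta_D,\ n\ge0).\tag{1}$$
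The first inequality implies that $d_\Sigma(x,\psi^nx)\le d_\Sigma(\delta,\psi^nx)+2b$. The chosen markings lie at bounded distance from $x$, so this is (B2) for $C$, after enlarging $R$. The second inequality gives (B2) for $D$.

With $R$ now fixed, take $h$ and $\kappa$ from Theorem 3.1. By Lemma 3.2(i), all heights exceed $h$ when $m$ and $n_0$ are large. We obtain hyperbolic metrics, and we use the bilipschitz maps to transfer the block decompositions from the models.

The models are built from finitely many compact pieces and from products over uniformly thick Teichmüller segments. So loops shorter than a uniform constant are null-homotopic. This bounds the injectivity radius from below.

The pieces are arranged along a ray or a circle. Hence each model has a Lipschitz height function to a ray or circle, under which preimages of unit intervals have uniformly bounded diameter and volume. It follows that $M$ is quasi-isometric to a ray, and that volumes of balls have a uniform linear bound in the radius. Balls in $\mathbb H^3$ grow exponentially, so the injectivity radius is bounded from above.

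Finally, a model block consists of $C$, $D$ and two products, and it is determined by $m$ and its parameter. This gives $v$. Every block contains a copy of $C$ that separates its two boundary components, and this gives $c$. ∎

From now on, $m$ and $n_0$ are as in Proposition 3.3.

**Theorem 3.4.** Every closed 3-manifold $N$ contains a connected open subset $M$ such that (i) $M$ has a complete hyperbolic metric of bounded geometry, quasi-isometric to a ray; (ii) inclusion induces an isomorphism $\widehat{\pi_1M}\to\widehat{\pi_1N}$.

**Proof.** Take $n_j=jn_0$. Proposition 3.3 gives (i).

For each $j$, the manifold $N$ is obtained from $K_j$ by attaching 2-handles along meridians of $H_j$, and then a 3-handle. Hence $\pi_1K_j\to\pi_1N$ is onto, and its kernel is normally generated by those meridians. In particular, $\pi_1M\to\pi_1N$ is onto.

It remains to show that every homomorphism $\rho$ from $\pi_1M$ to a finite group $Q$ factors through $\pi_1N$. Let $\gamma$ be a loop in $M$ that is null-homotopic in $N$. Choose $j$ such that $\gamma\subset K_j$ and $q(Q)$ divides $n_{j+1}$. By Lemma 2.2(i), applied to the block between $H_j$ and $H_{j+1}$, the homomorphism $\rho$ kills the meridians of $H_j$. Therefore $\rho(\gamma)=1$. ∎

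**Corollary 3.5.** There is a complete hyperbolic 3-manifold of bounded geometry, homeomorphic to an open subset of $\mathbb R^3$, that has no finite covers. In particular, some nontrivial torsion-free Kleinian group has no proper subgroup of finite index.

**Proof.** Take $N=S^3$. Then $M$ is a proper open subset of $S^3$, and $\widehat{\pi_1M}$ is trivial. The group $\pi_1M$ is nontrivial, since the injectivity radius of $M$ is finite. ∎

**4. Applications to Cantor sets and to limits of closed manifolds.** We use two results of Souto and Stover [**SS13**, Proposition 3.1 and §4].

(S1) Suppose that an open 3-manifold is exhausted by compact submanifolds $Y_1\subset Y_2\subset\cdots$, each in the interior of the next. Suppose that $Y_1$ and all components of the closures of the sets $Y_{j+1}\setminus Y_j$ are excellent, with all boundary components of genus 2. Then the manifold has a complete hyperbolic metric.

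(S2) Let $U\subset S^3$ be a genus 2 handlebody, and let $\eta>0$. The interior of $U$ contains finitely many, and at least two, disjoint genus 2 handlebodies of diameter less than $\eta$ whose exterior in $U$ is excellent.

**Theorem 4.1.** There is a Cantor set in $S^3$ whose complement has a complete hyperbolic metric and no finite covers.

**Proof.** We first show that $W_n$ is excellent for large $n$. In the notation of (1), put $y=\psi^nx$, and let $\delta\in\Delta_C$ and $\delta'\in\psi^n(\Delta_D)$. Then $(\delta\cdot y)_x\le b$, whereas
$$(\delta'\cdot y)_x=d_\Sigma(x,y)-(\delta'\cdot x)_y\ge d_\Sigma(x,y)-b.$$
The Gromov product is 1-Lipschitz in each variable, so $d_\Sigma(\delta,\delta')\ge d_\Sigma(x,y)-2b$. Thus the distance of the Heegaard splitting $W_n=C\cup\psi^n(D)$ tends to infinity. An essential sphere, disk, annulus or torus would force this distance to be at most 2 (see [**Sc06**]). So $W_n$ is excellent for large $n$.

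Let $V_1\subset S^3$ be a genus 2 handlebody with excellent exterior. Define finite disjoint unions $V_1\supset V_2\supset\cdots$ of genus 2 handlebodies as follows.

- If $j$ is odd, choose a multiple $n$ of $j!$ for which $W_n$ is excellent. Identify each component of $V_j$ with $H$, and replace it by $\psi^n(H^+)$ to obtain $V_{j+1}$.
- If $j$ is even, obtain $V_{j+1}$ by applying (S2) to each component of $V_j$, with $\eta=1/j$.

The intersection of the $V_j$ is a Cantor set, and its complement $M$ is hyperbolic by (S1).

Let $\rho$ be a homomorphism from $\pi_1M$ to a finite group $Q$. For odd $j\ge q(Q)$, Lemma 2.2(i) shows that $\rho$ kills the meridians of every component of $V_j$. Since $S^3$ is simply connected, these meridians normally generate the fundamental group of the exterior of $V_j$. The exteriors exhaust $M$, so $\rho$ is trivial. ∎

A closed hyperbolic manifold with a volume-random base point defines a probability measure on the space of pointed hyperbolic manifolds, with its geometric topology. *Benjamini–Schramm convergence* is weak convergence of these measures; see [**AB17**].

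**Theorem 4.2.** There is a sequence of closed hyperbolic 3-manifolds whose Benjamini–Schramm limit almost surely has bounded geometry and no finite covers.

**Proof.** Put $v_i=v(in_0)$. Choose integers $p_1=1,p_2,p_3,\ldots$ such that $2p_{i-1}$ divides $p_i$ and $p_i\ge2^iv_i$, for all $i\ge2$. Define the *level* $\ell(j)$ of $j\in\mathbb Z/p_k$ to be the largest $i\le k$ such that $p_i$ divides $j$. Let $X_k$ be the cyclic chain with $p_k$ blocks and parameters $n_j=\ell(j)n_0$. Its volume is at least $p_k/c$.

The pointed hyperbolic 3-manifolds with injectivity radius everywhere in $[\epsilon,1/\epsilon]$ form a compact space. So a subsequence of $(X_k)$ converges, and the limit has bounded geometry.

Fix a finite group $Q$, an integer $r>1$ and $\eta>0$. We claim that there is $r'$ such that, for all large $k$, the following holds at a proportion at least $1-\eta$ of the points $x\in X_k$:

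$(*)$ Every homomorphism $\pi_1B(x,r')\to Q$ kills all loops in $B(x,r)$.

Put $q=q(Q)$. Choose an integer $s>cr$, and let $w=s+2p_q$. Assume that $k>q$ and $p_k>2w+1$. If $x$ lies in block $j$, then $B(x,r)$ lies in blocks $j-s,\ldots,j+s$. Among any $2p_q$ consecutive indices there is one of level exactly $q$, and its parameter is divisible by $q$. By Lemma 2.3, every homomorphism to $Q$ from the fundamental group of the union of blocks $j-w,\ldots,j+w$ kills all loops in $B(x,r)$.

It remains to bound the diameter of this union for most $x$. Take $t$ with $p_t>w$. Call an index *bad* if some index within $w$ of it has level greater than $t$. The blocks of level greater than $t$ have total volume at most
$$\sum_{i>t}(p_k/p_i)\,v_i\le2^{-t}p_k.$$
Every other bad index has the form $j+u$, where $p_{t+1}$ divides $j$ and $0<|u|\le w$. There are at most $2wp_k/p_{t+1}$ of these. If such an index has level $i$, then $p_i$ divides $u$. So its block has volume at most a constant $v'$ that is independent of $t$ and $k$.

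The bad blocks therefore occupy a proportion at most $c(2^{-t}+2wv'/p_{t+1})$ of the volume. Choose $t$ to make this less than $\eta$. At all remaining points, $(*)$ holds for any fixed $r'$ greater than both $r$ and $(2w+1)\max_{i\le t}v_i$. This proves the claim.

The limit measure now gives mass at least $1-\eta$ to the closure of the set of pointed manifolds satisfying $(*)$. Let $(X,x)$ lie in that closure. For some nearby $(X',x')$ satisfying $(*)$, the ball $B(x',r')$ embeds in $X$ in such a way that the image of $B(x',r)$ contains $B(x,r-1)$. Hence every homomorphism $\pi_1X\to Q$ kills all loops in $B(x,r-1)$.

Since $\eta$ is arbitrary, this conclusion holds almost surely. There are only countably many pairs $(Q,r)$, so almost surely $\pi_1X$ has no nontrivial finite quotient. ∎

In the language of [**AB17**], the limit is an invariant random subgroup of ${\rm PSL}_2(\mathbb C)$ that is almost surely nontrivial, discrete, torsion-free and without proper subgroups of finite index.

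**5. Restrictions on finite completions.** Let $M$ be a 3-manifold for which $G=\widehat{\pi_1M}$ is finite. Deleting the boundary and a point, we may assume that $M$ is open. Let $\tilde M$ be the corresponding regular cover with group $G$. It has no finite covers.

Let $\mathcal E$ be the space of ends of $\tilde M$. Put $A=\mathbb Q/\mathbb Z$, and let $C(\mathcal E,A)$ be the $G$-module of locally constant functions $\mathcal E\to A$. Denote its quotient by the constant functions by $B$. We adapt the classical argument for free actions on spheres, using Tate cohomology as in [**Br82**, Chapter VI].

**Lemma 5.1.** (i) For every subgroup $P\le G$ and every integer $i$,
$$\hat H^i(P;B)\cong\hat H^{i-2}(P;\mathbb Z).$$

(ii) $G$ acts freely on $\mathcal E$.

**Proof.** (i) We have $H^1(\tilde M;\mathbb Z/n)=0$ for all $n\ge1$. Poincaré duality and the exact sequence for cohomology with compact supports give
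$$H_2(\tilde M;\mathbb Z/n)\cong H^1_c(\tilde M;\mathbb Z/n)\cong C(\mathcal E,\mathbb Z/n)/(\mathbb Z/n).$$
These isomorphisms are equivariant, because $G$ preserves orientation. Taking the direct limit over $n$, we find that $H_2(\tilde M;A)\cong B$.

The group $H_1(\tilde M;\mathbb Z)$ has no nontrivial finite quotient, so it is divisible. Hence $H_1(\tilde M;A)=0$. Also $H_3(\tilde M;A)=0$, since $\tilde M$ is open.

Lift a triangulation of $M$. Let $C_*$ be the resulting chain complex with coefficients in $A$, and let $Z_2$ be its module of 2-cycles. We have exact sequences
$$0\to Z_2\to C_2\to C_1\to C_0\to A\to0,\qquad 0\to C_3\to Z_2\to B\to0.$$
Each $C_i$ is an induced $P$-module, so its Tate cohomology vanishes. Therefore
$$\hat H^i(P;B)\cong\hat H^{i-3}(P;A)\cong\hat H^{i-2}(P;\mathbb Z).$$

(ii) Suppose that a subgroup $P$ of prime order $p$ fixes an end $\xi$. As a $P$-module, $B$ is then the module of functions vanishing at $\xi$. Choose a function $s:A\to A$ with $s(0)=0$ and $p\,s(a)=a$ for all $a$. If $f\in B$ is $P$-invariant, then so is $s\circ f$, and the norm of $s\circ f$ is $f$. Thus $\hat H^0(P;B)=0$. But by (i) this group is $\hat H^{-2}(P;\mathbb Z)\cong\mathbb Z/p$, a contradiction. ∎

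**Theorem 5.2.** Let $M$ be a 3-manifold, compact or not, such that $G=\widehat{\pi_1M}$ is finite. Then (i) $G$ has periodic cohomology, with period dividing 4; (ii) every element of order 2 in $G$ is central.

**Proof.** (i) The space $\mathcal E$ is compact, Hausdorff and totally disconnected, so the free action of $G$ has a clopen fundamental domain. Hence $C(\mathcal E,A)$ is an induced module, and
$$\hat H^2(G;B)\cong\hat H^3(G;A)\cong\hat H^4(G;\mathbb Z).$$
By Lemma 5.1(i), the left side is $\hat H^0(G;\mathbb Z)=\mathbb Z/|G|$. The condition $\hat H^4(G;\mathbb Z)\cong\mathbb Z/|G|$ is equivalent to (i) [**Br82**, VI.9.1].

(ii) By a theorem of Milnor [**Mi57**], it suffices to make $G$ act freely on a closed manifold with the mod 2 homology of $S^3$. For the rest of the proof, homology has coefficients in $\mathbb Z/2$.

The fundamental domain gives an equivariant locally constant map $\mathcal E\to G$. Choose a compact connected submanifold $K\subset M$, with preimage $\tilde K$, such that every component of $\tilde M\setminus\tilde K$ contains an end and the map is constant on its ends. Then $G$ permutes these components freely. So the cover is trivial over $M\setminus K$.

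By adding neighborhoods of arcs to $K$, we arrange that the closure $U$ of each component of $M\setminus K$ has connected boundary $S$. The kernel of $H_1(S)\to H_1(U)$ is isotropic for the intersection form, and so it lies in a Lagrangian subspace. The mapping class group of $S$ acts transitively on mod 2 Lagrangians. Hence this subspace is the kernel of $H_1(S)\to H_1(V)$ for some handlebody $V$ bounded by $S$. It follows that the surjection $H_1(S)\to H_1(V)$ factors through a linear surjection $H_1(U)\to H_1(V)$.

Replace each $U$ by its $V$ to obtain a closed manifold $N$. The cover $\tilde K\to K$ extends to a $G$-cover $\tilde N\to N$ that is trivial over each $V$. Both $\tilde M$ and $\tilde N$ are obtained from $\tilde K$ by attaching manifolds along their connected boundaries. So $\tilde K$ and $\tilde N$ are connected. By the Mayer–Vietoris sequence, the maps $H_1(U)\to H_1(V)$ induce a surjection $H_1(\tilde M)\to H_1(\tilde N)$. Since $H_1(\tilde M)=0$, the manifold $\tilde N$ is a mod 2 homology sphere. ∎

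**Corollary 5.3.** Every finite subgroup of ${\rm SO}(4)$ that acts freely on $S^3$ is the profinite completion of a nontrivial torsion-free Kleinian group. A finite group that is abelian or of odd order is such a completion if and only if it is cyclic.

**Proof.** For the first statement, apply Theorem 3.4 to the quotient of $S^3$. Milnor [**Mi57**] lists the finite groups that satisfy both conclusions of Theorem 5.2. Apart from the cyclic groups, all are nonabelian and of even order. ∎

**6. Conclusion.** Neither bounded geometry nor an embedding in $S^3$ forces a hyperbolic 3-manifold to have a finite cover. Our arguments leave three matters undecided.

First, the classification of finite completions is not complete. Besides the groups in Corollary 5.3, Milnor's list contains the families $Q(8n,k,l)$ and $P''_{48r}$, and their products with cyclic groups of coprime order.

**Question 6.1.** Which of these groups are profinite completions of torsion-free Kleinian groups?

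Second, the proof of Theorem 4.1 may use infinitely many different pieces, and it gives no control of the injectivity radius.

**Question 6.2.** Can the Cantor set complement in Theorem 4.1 have bounded geometry?

Finally, our manifolds contain arbitrarily long product regions. A base point deep inside such a region sees only a surface group, which has many finite quotients.

**Question 6.3.** Is there a hyperbolic 3-manifold of bounded geometry such that every geometric limit obtained by moving the base point has no finite covers?
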